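# Torsion in lattice cohomology and in the Heegaard Floer homology of homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Némethi's conjecture identifying lattice cohomology with Heegaard Floer homology, with integer coefficients, for negative surgeries on connected sums of algebraic knots. We determine exactly which cohomological degrees can carry torsion in this family, and show that every finite abelian group occurs. In particular, every finite abelian group is a summand of $HF^+$ of an integral homology sphere. The same construction shows that the correction term of a homology sphere depends on the characteristic of the coefficient field.

## 1. Introduction

Let $\Gamma$ be a negative definite plumbing tree of spheres, with lattice $L$ and boundary $Y$. For a characteristic element $k$ put $\chi_k(l)=-(l,l+k)/2$. Let $S_n\subset L\otimes\mathbb R$ be the union of the unit cubes on whose vertices $\chi_k\le n$. Némethi [N2] introduced the lattice cohomology
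$$\mathbb H^q(\Gamma,k)=\bigoplus_n H^q(S_n;\mathbb Z),$$
on which $U$ acts by restriction. He proved that, up to a shift of $n$, it is an invariant of $(Y,[k])$. He conjectured [N2, 5.2.4] that $\bigoplus_q\mathbb H^q$ is the $\mathbb Z[U]$-module $HF^+(-Y,[k])$.

**Previous results.** Over $\mathbb Z$ the conjecture was proved for almost rational graphs [OS2, N1], where all the groups are free. The Euler characteristics agree for all graphs [N3]. Over $\mathbb F_2$, Ozsváth, Stipsicz and Szabó [OSS] treated further classes, and Zemke [Z] proved the conjecture for all graphs.

These results do not decide whether either theory has torsion. Jabuka and Mark [JM] found torsion in $HF^+(\Sigma_g\times S^1)$, where $b_1>0$. To my knowledge, no torsion was known in the lattice cohomology or the Heegaard Floer homology of a rational homology sphere. Nor do I know an earlier example in which the correction term depends on the coefficient field.

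**New results.** An *algebraic knot* is the link of a singular irreducible plane curve germ. Let $K=K_1\#\cdots\#K_\nu$ be a sum of algebraic knots and let $d\ge1$. Then $Y=S^3_{-d}(K)$ is the link of a normal surface singularity. Its graph $\Gamma$ is recalled in §2.2.

**Theorem A.** *For every such $Y$ and every $k$ there is an isomorphism of relatively graded $\mathbb Z[U]$-modules*
$$HF^+(-Y,[k];\mathbb Z)\cong\bigoplus_q\mathbb H^q(\Gamma,k),$$
*where $H^q(S_n)$ is placed in degree $2n-q$.*

**Theorem B.** *Fix $\nu$ and $q$.*

1. *Unless $3\le q\le\nu-2$, the group $\mathbb H^q(\Gamma,k)$ is torsion-free for all $K_1,\dots,K_\nu$, $d$ and $k$.*
2. *Let $3\le q\le \nu-2$, and let $T$ be a finite abelian group. There are $\nu$ algebraic knots such that, for every $d\geq 1$, the group $T$ is a direct summand of $H^q(S_n;\mathbb Z)$ for some $k$ and $n$.*

*In particular, every finite abelian group is a direct summand of $HF^+(-Y;\mathbb Z)$ for an integral homology sphere singularity link $Y=S^3_{-1}(K_1\#\cdots\#K_5)$.*

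For $p$ a prime or $0$, let $d_p:\Theta^3_{\mathbb Z}\to2\mathbb Z$ be the correction term homomorphism [OS1] on the homology cobordism group, computed over $\mathbb F_p$ or $\mathbb Q$ respectively.

**Theorem C.** *For every prime $p$ and every $C>0$ there is an integral homology sphere $Y$ with $d_p(Y)<d_{p'}(Y)-C$ for all $p'\ne p$. It is $+1$ surgery on a sum of three algebraic knots and the mirrors of two more. The homomorphisms $d_0,d_2,d_3,d_5,\dots$ are linearly independent.*

Theorem A is proved by carrying out over $\mathbb Z$ ideas from [NR, OSS, BL, BLZ]. The main new ingredient is the construction in §3. There, $\nu-1$ of the knots give all cubes of a fixed dimension in a large grid nearly the same weight. The last knot, a long iterated cable, then selects an arbitrary set of these cubes.

I do not prove the integral conjecture for all graphs, and I make no claim about torsion in $\widehat{HF}$.

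## 2. Reduction to staircases

### 2.1. Staircases

Let $K$ be an algebraic knot whose semigroup $\mathcal S\subset\mathbb Z_{\ge0}$ has $\delta$ gaps. For the unknot take $\mathcal S=\mathbb Z_{\ge0}$. For $t\in\mathbb Z$ set
$$\alpha_K(t)=\#\{s\in\mathcal S:s<\delta+t\},\qquad \beta_K(t)=\alpha_K(t)-t,\qquad W_K=\alpha_K+\beta_K,$$
and interpolate linearly. On each unit step, either $\alpha_K$ rises by $1$ or $\beta_K$ drops by $1$, and the other is constant. Thus $W_K$ is $1$-Lipschitz. Moreover
$$W_K(t)\ge|t|,\quad\text{with equality for }|t|\ge\delta. \tag{1}$$

Suppose a cube complex $Z$ has two integer functions $\alpha,\beta$ on its vertices. Let $Z(a,b)$ be the union of the cubes on whose vertices $\alpha\le a$ and $\beta\le b$. Put
$$\mathcal M(Z)=\bigoplus_{a,b\in\mathbb Z}C_*(Z(a,b)).$$
This is a complex of free $\mathbb Z[u,v]$-modules with one generator for each cube. Here $u$ and $v$ act by the inclusions raising $a$ and $b$. On a product of complexes we add the functions, so that $\mathcal M(Z\times Z')=\mathcal M(Z)\otimes_{\mathbb Z[u,v]}\mathcal M(Z')$.

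Let $Q_K$ be $\mathbb R$ with the functions $\alpha_K,\beta_K$. Every $Q_K(a,b)$ is empty or an interval. Hence $\mathcal M(Q_K)$ is a free resolution of the monomial ideal
$$\mathfrak a_K=(u^{\alpha_K(t)}v^{\beta_K(t)}:t\in\mathbb Z).$$
The same holds for the subcomplex $[-R,R]$, for any integer $R\ge\delta$.

For a sum of $\nu$ algebraic knots put $Q=\prod Q_{K_i}=\mathbb R^\nu$. The functions $\alpha=\sum\alpha_{K_i}(t_i)$ and $\beta=\sum\beta_{K_i}(t_i)$ are affine on each cube, and
$$2\max(\alpha,\beta)=\sum W_{K_i}(t_i)+\Big|\sum t_i\Big|. \tag{2}$$

### 2.2. The plumbing

Let $\Gamma_i$ be the minimal embedded resolution graph of the germ defining $K_i$. It is rational, and its lattice $L_i$ is unimodular. Write $\chi_i$ for its canonical weight function.

Let $v_i$ be the vertex meeting the strict transform. Define $G_i\in L_i$ by $(G_i,E_{v_i})=-1$ and $(G_i,E_w)=0$ for $w\neq v_i$. Put $m_i=-G_i^2$; this is also the coefficient of $E_{v_i}$ in $G_i$.

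In the basis of total transforms of the exceptional curves, $\chi_i(c)=\sum c_j(c_j+1)/2$, and the coordinates of $G_i$ form the multiplicity sequence. Hence
$$\min\chi_i=0,\qquad \chi_i(-G_i)=\delta_i,\qquad m_i\ge2\delta_i .$$

The graph $\Gamma$ of $S^3_{-d}(K)$ is obtained by joining all the $v_i$ to a new vertex $E_0$ of square $-d-\sum m_i$; see [NR]. Put $\Phi=E_0+\sum G_i$. Then $L=\bigoplus L_i\oplus\mathbb Z\Phi$ is an orthogonal sum, and $\Phi^2=-d$.

Changing $k$ within its class only shifts $n$. We therefore assume that $k$ is canonical on each $L_i$. The number $\kappa=(k,\Phi)$ can be any integer congruent to $d$ modulo $2$. Set
$$\psi(z)=\tfrac12(dz^2-\kappa z),\qquad s_z=\psi(z)-\psi(z+1)=\tfrac12(\kappa-d)-dz .$$

Give $P_i=L_i\otimes\mathbb R$, with its usual cubes, the functions
$$\alpha(l)=\chi_i(l),\qquad\beta(l)=\chi_i(l-G_i)=\chi_i(l)+\delta_i-l_{v_i},$$
and let $P=\prod P_i$. For a vertex $l$ of $P$,
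$$\chi_k(l+z\Phi)=\alpha(l)+\psi(z),\qquad \chi_k(l+z\Phi+E_0)=\beta(l)+\psi(z+1).$$
Cut $S_n$ according to the coefficient of $E_0$. The *slab* over $[z,z+1]$ is the double mapping cylinder of
$$P(a,\infty)\supset P(a,a+s_z)\subset P(\infty,a+s_z),\qquad a=n-\psi(z). \tag{3}$$
Its two ends are the *slices* over $z$ and $z+1$.

By rationality, $P_i(a,\infty)$ is contractible for $a\ge0$ [N2, 4.1.5]. So $\bigoplus_aC_*(P_i(a,\infty))$ is a free resolution of $\mathbb Z[u]$, and the tensor product of these complexes is one too. Thus every slice is empty or acyclic. Applying Mayer–Vietoris, one slab at a time, gives
$$H^q(S_n)\cong\bigoplus_z\widetilde H^{q-1}\big(P(n-\psi(z),\,n-\psi(z+1))\big)\qquad(q\ge1). \tag{4}$$

**Lemma 1.** *There is a homotopy equivalence $\mathcal M(P)\simeq\mathcal M(Q)$ preserving $a$, $b$ and the dimension. In particular, $P$ may be replaced by $Q$ in (4).*

*Proof.* It suffices to take $\nu=1$ and show that $\mathcal M(P)$ resolves $\mathfrak a_K$. We drop the index $i$.

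For $\nu=1$ the graph $\Gamma$ is almost rational, so the left side of (4) vanishes [N2, 4.3.2–4.3.3; LN]. Every pair $(a,b)$ occurs on the right side for some $n$ and $\kappa$. Hence every $P(a,b)$ is empty or acyclic. It remains to show that $P(a,b)$ is nonempty exactly when $Q_K(a,b)$ is.

Let $I(l)\subset\mathcal O_{\mathbb C^2,0}$ be the ideal of functions whose divisor on the resolution is at least $l$. If $l$ is antinef, meaning $(l,E_w)\le0$ for all $w$, then $I(l)$ has colength $\chi(l)$ by the Hoskin–Deligne formula. From any $l$, Laufer's algorithm (add $E_w$ whenever $(l,E_w)>0$) reaches the least antinef cycle above $l$. It does not change $I(l)$ or increase $\chi$. So the colength of $I(l)$ is always at most $\chi(l)$.

Let $J_x$ be the ideal of functions of order at least $x$ on the branch. Its colength is $\alpha_K(x-\delta)$. Since $I(l)\subset J_{l_v}$, the integer $t=l_v-\delta$ satisfies $\alpha_K(t)\le\alpha(l)$ and $\beta_K(t)\le\beta(l)$. This proves one direction.

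For the other it suffices to consider $|t|\le\delta$, so that $x=\delta+t\in[0,m]$. A function whose strict transform meets $E_v$ has order at least $m$ along $E_v$. For any other function, the orders along $E_v$ and on the branch agree. Hence $I(xE_v)=J_x$. The least antinef cycle $l\ge xE_v$ therefore has $\alpha(l)=\alpha_K(t)$ and $\beta(l)\le\beta_K(t)$. ∎

**Proof of Theorem B(1).** The group $\mathbb H^0$ is free, so let $q\ge1$. Let $\widehat Q\subset\mathbb R^\nu$ be the compact polyhedron of all points with $\alpha\le a$ and $\beta\le b$.

Each closed cube $\square$ has a vertex $o$ such that moving any coordinate towards $o$ increases neither $\alpha$ nor $\beta$. So $Q(a,b)\cap\square$ and $\widehat Q\cap\square$ are both empty or both star-shaped about $o$. By gluing over the cubes, the inclusion $Q(a,b)\subset\widehat Q$ is a homotopy equivalence.

Now vary $t_1$ until $\sum t_i=a-b$. Since $\alpha-\beta=\sum t_i$, while $\alpha$ is nondecreasing and $\beta$ is nonincreasing in $t_1$, this motion stays in $\widehat Q$. Thus $Q(a,b)$ is homotopy equivalent to a compact polyhedron in $\mathbb R^{\nu-1}$. The group $H^j$ of such a polyhedron is torsion-free for $j\le1$. By Alexander duality it is also torsion-free for $j\ge\nu-2$. Apply (4) and Lemma 1. ∎

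### 2.3. Floer homology

For a knot $J\subset S^3$ let $C=CFK^\infty(J;\mathbb Z)$, and put
$$A_s^-=C\{i\le0,\ j\le s\},\qquad A_s^+=C\{\max(i,j-s)\ge0\}.$$
For a field $\mathbb F$, define $V_s(J;\mathbb F)$ by requiring the image of $H_*(A_s^-;\mathbb F)$ in $H_*(C;\mathbb F)=\mathbb F[U,U^{-1}]$ to be $U^{V_s}\mathbb F[U]$. We use the following results.

* **(F1)** Connected sum corresponds to tensor product. The complex of the mirror is the graded dual, with both filtrations negated [OS3].
* **(F2)** For large $N$, the complex $A_s^+$ computes $HF^+(S^3_N(J),[s])$ [OS3].
* **(F3)** For $d\geq 1$, the relatively graded $\mathbb Z[U]$-module $HF^+(S^3_d(J),[s_0])$ is the homology of the cone of $\bigoplus A_s^+\to\bigoplus B_s^+$, with $s\equiv s_0\pmod d$. Here $B_s^+=C\{i\ge0\}$. The components are the projections $A_s^+\to B_s^+$ and $A_s^+\to C\{j\ge s\}\simeq B_{s+d}^+$ [OS5, Theorem 1.1 and §4].
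* **(F4)** The correction term of $S^3_1(J)$ over $\mathbb F$ is $-2V_0(J;\mathbb F)$ [NW, Proposition 1.6]. This consequence of the mapping cone formula is derived in the same way over every field.

Put $\mathcal M(J)=\bigoplus_sA_s^-$. Let $v$ act by the inclusion $A_s^-\subset A_{s+1}^-$, and let $u$ act by $U:A_s^-\to A_{s-1}^-$. This is a finitely generated free complex over $\mathbb Z[u,v]$. It carries the same information as the bifiltered complex $C$. On $\mathcal M(Z)$, give $C_q(Z(a,b))$ Maslov degree $q-2a$ and $s=b-a$.

**Lemma 2.** *For an algebraic knot $K$, there is a graded homotopy equivalence $\mathcal M(K)\simeq\mathcal M(Q_K)$ over $\mathbb Z[u,v]$.*

*Proof.* In the plumbing description of $S^3_{m+1}(K)$, the vertex $E_0$ has square $+1$. Blowing it down gives the resolution graph with one Euler number lowered. That graph is rational, so $S^3_{m+1}(K)$ is an L-space over $\mathbb Z$ [N1]. All larger integer surgeries are then L-spaces over $\mathbb Z$ [OS4, §2].

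By (F2) and the isomorphism $C/A_s^-\cong A_s^+$, the module $H_*(A_s^-)$ maps isomorphically onto some $U^{V_s}\mathbb Z[U]\subset H_*(C)$. These groups are free, so $V_s$ may be computed modulo $2$. There it equals $\alpha_K(-s)$ [OS4, BL]. Thus $H_*(\mathcal M(K))\cong\mathfrak a_K$.

The resolution $\mathcal M([-\delta,\delta])$ has length one. Send its vertices to cycles representing the corresponding monomials, and its edges to chains bounding the corresponding relations. This defines a quasi-isomorphism to $\mathcal M(K)$.

The cone of this map is free and acyclic, so its module of cycles is its own syzygy. Since $\mathbb Z[u,v]$ has finite global dimension, that module is projective. Hence the cone is contractible. ∎

**Proof of Theorem A.** Lemmas 1 and 2 and (F1) give $\mathcal M(K)\simeq\mathcal M(P)$. Put $\mathcal D_s=C\{i\le0\text{ or }j\le s\}$. Under the equivalence, $\mathcal D_s$ corresponds to
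$$\bigoplus_aC_*\big(P(a,\infty)\cup P(\infty,a+s)\big).$$
The subcomplexes $C\{i\le0\}$ and $C\{j\le s\}$ correspond to the two members of the union. Each has homology $\mathbb Z[U]$. Let $\xi_s,\xi'_s\in\mathcal D_s$ be cycles representing their respective generators.

The cylinder (3) is homotopy equivalent to the union of its ends in $P$, compatibly with $n$. There is an exact sequence
$$0\to\bigoplus_{n,z}C_*(\text{slice})\to\bigoplus_{n,z}C_*(\text{slab})\to\bigoplus_nC_*(S_n)\to0 .$$
So $\bigoplus_n C_*(S_n)$, graded by $q-2n$, is quasi-isomorphic over $\mathbb Z[U]$ to the cone of
$$\bigoplus_z\mathbb Z[U]\longrightarrow\bigoplus_z\mathcal D_{s_z},\qquad 1_z\longmapsto\pm\xi_{s_z}\pm\xi'_{s_z+d}. \tag{5}$$
The signs do not matter, because the summands are arranged along a line. Since $\psi(z)\to\infty$ as $|z|\to\infty$, this cone has finite rank in each degree.

On the other hand, $-Y=S^3_d(\overline K)$, where $\overline K$ is the mirror. By (F1), $A^+_{-s}(\overline K)$ is the graded dual of $\mathcal D_s$. Its two projections are dual to the inclusions of $C\{i\le0\}$ and $C\{j\le s\}$. A chain map out of $\mathbb Z[U]$ is determined up to homotopy by the homology class of the image of $1$. Hence the dual of the cone in (F3) is also quasi-isomorphic to the cone of (5).

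The label $-s_z\equiv(d-\kappa)/2\pmod d$ is that of $[k]$ up to conjugation, because $\Phi$ generates the second homology of the surgery trace. Both theories are invariant under conjugation. Taking graded duals proves the theorem. ∎

## 3. Prescribing the weight function

Write $\|x\|$ for the distance from $x\in\mathbb R$ to $\mathbb Z$, and $|x|_1$ for the $\ell^1$-norm of a vector.

### 3.1. Cabling

Call $f:\mathbb R\to\mathbb R$ *$e$-realizable* if for every $R$ there are a knot $K$, algebraic or trivial, and a constant $C_K$ such that
$$W_K-C_K\ge f-e\ \text{ on }\mathbb R,\qquad W_K-C_K\le f+e\ \text{ on }[-R,R].$$
The unknot shows that $|t|$ is $0$-realizable.

**Lemma 3.** *Let $f$ be $e$-realizable, let $p\ge3$ be odd, and let $\varepsilon\in\{1,-1,0\}$. Then*
$$t\mapsto f(t/p)+\varepsilon p\,\|t/p\|$$
*is $(e+2)$-realizable by algebraic knots.*

We call this *the operation* $(p,\varepsilon)$.

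*Proof.* Given $R$, choose $K$ as in the definition for $f$. Write $p=2h+1$. Choose a large $q$ congruent modulo $p$ to $1$, $-1$ or $2$, according as $\varepsilon=1$, $-1$ or $0$.

For large $q$, the $(p,q)$-cable $K'$ of $K$ is algebraic. Its semigroup is $\bigsqcup_{j=0}^{p-1}(jq+p\mathcal S)$, and $\delta'=p\delta+h(q-1)$; see [W]. For an integer $y$, let $\langle y/p\rangle=\lceil(y-h)/p\rceil$ be the integer nearest to $y/p$. Counting each of the $p$ pieces of the semigroup gives, for $t\in\mathbb Z$,
$$\alpha_{K'}(t)=\sum_{j=-h}^h\alpha_K\Big(\Big\langle\frac{t+jq}p\Big\rangle\Big).$$
The numbers $t+jq$ run through all residues modulo $p$, so the arguments on the right add up to $t$. The same formula therefore holds with $W$ in place of $\alpha$. Applying (1) to the terms with $j\ne0$ gives
$$W_{K'}(t)\ge W_K(\langle t/p\rangle)+\Theta(t),\qquad \Theta(t)=\sum_{j=1}^h\Big(\Big\langle\frac{t+jq}p\Big\rangle-\Big\langle\frac{t-jq}p\Big\rangle\Big). \tag{6}$$
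Equality holds for $|t|\le R+1$ once $q$ is large.

The increment $\Theta(t+1)-\Theta(t)$ is $+1$ if $h-t\equiv jq\pmod p$ for some $1\le j\le h$. It is $-1$ if $h-t\equiv-jq$ for such a $j$, and it is $0$ if $t\equiv h$. For $q\equiv\pm1$ this gives $\Theta(t)=\text{const}\pm p\|t/p\|$. For $q\equiv2$ the nonzero increments alternate in sign, so $\Theta$ is within $\frac12$ of a constant.

Finally, let $t$ be real and let $t_0$ be a nearest integer. Then $W_{K'}(t_0)$, $W_K(\langle t_0/p\rangle)$ and $\Theta(t_0)$ are within $\frac12$ of $W_{K'}(t)$, $W_K(t/p)$ and $\text{const}+\varepsilon p\|t/p\|$, respectively. The lemma follows from (6). ∎

### 3.2. Selecting cubes

Fix integers $1\le D<M$ and $\Lambda\ge1$. Let $B=[0,\Lambda]^M$, divided into unit cubes. Let $X$ be any subcomplex lying between two consecutive skeleta:
$$B^{(D-1)}\subset X\subset B^{(D)}.$$
Define the folding map $\rho:\mathbb R^M\to B$ by $\rho(x)_i=\operatorname{dist}(x_i,2\Lambda\mathbb Z)$, and put $\widetilde X=\rho^{-1}(X)$.

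Index the cubes $\square_c$ of $\mathbb R^M$ by their centres $c\in\frac12\mathbb Z^M$. The dual cube $\square_c^*$ is given by $x_i=c_i$ when $c_i\notin\mathbb Z$, and $|x_i-c_i|\le\frac12$ when $c_i\in\mathbb Z$. Then
$$\sum_i\|x_i\|=\begin{cases}\frac12\dim\square_c-|x-c|_1,&x\in\square_c,\\[2pt] \frac12\dim\square_c+|x-c|_1,&x\in\square_c^*.\end{cases} \tag{7}$$

Let $X^*$ be the union of the duals of the cubes not contained in $\widetilde X$. In the barycentric subdivision, $\widetilde X$ and $X^*$ are full subcomplexes on complementary vertex sets. The usual linear retraction therefore gives:

**(R)** $\mathbb R^M\setminus X^*$ deformation retracts onto $\widetilde X$, and each point stays in every closed cube that contains it.

Put $X_0=B^{(D-1)}$. Statement (R) applies to $X_0$ as well.

**Proposition 4.** *Fix $X$ and signs $\sigma_1,\dots,\sigma_M\in\{\pm1\}$. There is a constant $e$ with the following property. For arbitrarily large $A$, there are even $e$-realizable functions $f_0,\dots,f_M$ and numbers $\ell_i>0$ such that*
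$$f_0\Big(\sum_{i=1}^M\ell_ix_i\Big)+\sum_{i=1}^M\sigma_if_i(\ell_ix_i)=\mathrm{const}+F(x)+\sum_{i=1}^M\sigma_i|x_i|, \tag{8}$$
*where*
$$F\le-A+|x|_1\ \text{ on }\widetilde X,\qquad F\ge A-|x|_1\ \text{ on }X^*,\qquad F\ge-A-|x|_1\ \text{ on }X_0^*. \tag{9}$$

*Proof.* **Step 1: expansion in triangle waves.** Put $\varphi(c)=-1$ if $\square_c\subset\widetilde X$, and $\varphi(c)=1$ otherwise. This is an even function on the finite group $(\frac12\mathbb Z/2\Lambda\mathbb Z)^M$. It is therefore a real linear combination of the functions $\cos(2\pi\,\theta\cdot c)$ with $\theta\in\frac1{2\Lambda}\mathbb Z^M$.

Möbius inversion of the Fourier series of $\|y\|$ gives the absolutely convergent expansion
$$\cos2\pi y=\frac{\pi^2}2\sum_{j\ge1\text{ odd}}\frac{\operatorname{M\ddot ob}(j)}{j^2}\Big(\frac14-\|jy\|\Big).$$
Subspaces of a finite-dimensional space are closed. So $\varphi$ lies in the real span of $1$ and the functions $\|\theta\cdot c\|$. All these functions take rational values, so $\varphi$ lies in their rational span. Clearing denominators and repeating terms, we get
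$$b_0\,\varphi(c)=\sum_{k=1}^r\varepsilon_k\|\theta_k\cdot c\|-\gamma,\qquad b_0\in\mathbb Z_{>0},\quad\varepsilon_k=\pm1. \tag{10}$$
These data depend only on $X$. Put $e=4r+4$. Take any odd $\omega\ge4r+4$, and set $A=\omega b_0$.

**Step 2: encoding the frequencies.** For each $1\le i\le M$ we choose
$$\mu_i=\sum_{k=0}^r\lambda_{ik}\,\omega^{2k},\qquad\lambda_{ik}\in[1,3).$$
The real numbers $\lambda_{ik}$ are chosen in the order $k=r,\dots,0$ so that
$$\sum_{j\ge k}\lambda_{ij}\,\omega^{2(j-k)}\equiv\theta_{k,i}\pmod2,$$
where we put $\theta_{0,i}=1$. Then $\mu_i$ is an odd integer with $3\le\mu_i\le4\omega^{2r}$. For $k\ge1$, the number $\mu_i/\omega^{2k}$ is within $3/(\omega^2-1)\le4/\omega^2$ of $\theta_{k,i}+2\mathbb Z$.

Define
$$g_0(y)=\frac{|y|}{\omega^{2r+1}}+\omega\sum_{k=1}^r\varepsilon_k\Big\|\frac y{\omega^{2k}}\Big\|,\qquad g(x)=g_0(\mu\cdot x)-\omega\gamma .$$
For $c\in\frac12\mathbb Z^M$, the number $\mu\cdot c/\omega^{2k}$ is within $4|c|_1/\omega^2$ of $\theta_k\cdot c+\mathbb Z$. By (10),
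$$|g(c)-A\varphi(c)|\le\frac{4+4r}\omega\,|c|_1\le|c|_1. \tag{11}$$

**Step 3: the functions.** Choose an odd $N\ge3$ such that $g$ is $(N-1)$-Lipschitz for $|\cdot|_1$. Put $\ell_i=N\mu_i$ and
$$f_0(t)=g_0(t/N),\qquad f_i(t)=|t|/\ell_i+\sigma_iN\,\|t/\ell_i\|\quad(i\ge1).$$
Starting from $|t|$, we obtain $f_i$ by the operations $(N,\sigma_i),(\mu_i,0)$. We obtain $f_0$ by the $2r+2$ operations
$$(\omega,0);\quad(\omega,\varepsilon_r),(\omega,0);\quad\dots;\quad(\omega,\varepsilon_1),(\omega,0);\quad(N,0).$$
By Lemma 3, all these functions are $e$-realizable by algebraic knots. Identity (8) holds with
$$F(x)=N\Big(\sum_i\|x_i\|-\frac D2\Big)+g(x).$$

**Step 4: the estimates.** If $x\in\square_c\subset\widetilde X$, then $\dim\square_c\le D$. By (7), the choice of $N$, and (11),
$$F(x)\le g(c)-|x-c|_1\le-A+|c|_1-|x-c|_1\le-A+|x|_1 .$$
If $x\in\square_c^*$ and $\dim\square_c\ge D$, then in the same way
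$$F(x)\ge g(c)+|x-c|_1\ge A\varphi(c)-|x|_1 .$$
Every cube not contained in $\widetilde X_0$, and so every cube not contained in $\widetilde X$, has dimension at least $D$. This gives the other two inequalities in (9). ∎

## 4. Torsion

**Theorem 5.** *For every $X$ as in §3.2 there are algebraic knots $K_0,\dots,K_M$ and an integer $n$ such that $X$ is a retract of $Q(n,n)$.*

*Proof.* Put $\nu=M+1$. Apply Proposition 4 with all signs positive. Put $E=\nu e$ and take $A>2\Lambda M+E+2\nu+1$. Realize each $f_i$ by a knot $K_i$, with $R=\Lambda\sum\ell_i$.

Let $w=2\max(\alpha,\beta)$ on $Q=\mathbb R^{M+1}$, and define
$$\iota(x)=\Big(-\sum\ell_ix_i,\ \ell_1x_1,\dots,\ell_Mx_M\Big),\qquad\pi(t)=(t_1/\ell_1,\dots,t_M/\ell_M).$$
Since $W_{K_0}$ is $1$-Lipschitz,
$$W_{K_0}(t_0)+|t_0+y|\ge W_{K_0}(-y)\quad\text{for all }t_0,y. \tag{12}$$
By (2), (8) and (12), there is a constant $w_0$ such that
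$$\begin{aligned} w(t)&\ge w_0+F(\pi t)+|\pi t|_1-E &&\text{for all } t,\\ w(\iota x)&\le w_0+F(x)+|x|_1+E &&\text{for } x\in B.\end{aligned}$$
By (9), we get $w\le w_0-A+2\Lambda M+E$ on $\iota(X)$, and $w\ge w_0+A-E$ on $\pi^{-1}(X^*)$.

Choose $n$ with $|2n-w_0|\le1$. The function $w$ varies by at most $2\nu$ on each cube, so $\iota(X)\subset Q(n,n)$. Also $w\le2n$ on $Q(n,n)$, so $\pi(Q(n,n))$ misses $X^*$. The composite
$$X\xrightarrow{\ \iota\ }Q(n,n)\xrightarrow{\ \pi\ }\mathbb R^M\setminus X^*\xrightarrow{\ \mathrm{(R)}\ }\widetilde X\xrightarrow{\ \rho\ }X$$
is the identity. ∎

**Proof of Theorem B(2).** Put $M=\nu-1$ and $D=q-1$, so that $2\le D\le M-2$.

Take a polyhedral solid torus in $\mathbb R^3\times\{0\}$ and a simple closed polygon in it that winds $j$ times. Cone off the polygon from a point of $\mathbb R^3\times\{1\}$. The union of the solid torus and the cone is a polyhedron in $\mathbb R^4$ with $H_1=\mathbb Z/j$. Taking disjoint unions and suspending $D-2$ times, we get a compact polyhedron $Z\subset\mathbb R^{D+2}\subset\mathbb R^M$ with $\operatorname{Tors}H_{D-1}(Z)\cong T$.

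After a large dilation and a translation, the union $Z'$ of the unit cubes meeting $Z$ retracts onto $Z$ and lies in a box $B=[0,\Lambda]^M$. Put $X=B^{(D-1)}\cup Z'^{(D)}$.

The torsion of $H_{D-1}$ of a cube complex is the torsion of the cokernel of $\partial:C_D\to C_{D-1}$. It therefore depends only on the set of $D$-cubes. Hence $T$ is a summand of
$$\operatorname{Tors}H_{D-1}(Z')\cong\operatorname{Tors}H_{D-1}(X)\cong\operatorname{Tors}H^D(X).$$
By Theorem 5, $T$ is a summand of $H^{q-1}(Q(n,n))$ for a suitable sum of $\nu$ algebraic knots.

For any $d$, take $\kappa=d$, so that $\psi(0)=\psi(1)=0$. By Lemma 1, $H^{q-1}(Q(n,n))$ is the term $z=0$ in (4). This proves (2). The last assertion of Theorem B follows from Theorem A with $\nu=5$, $q=3$ and $d=1$. ∎

## 5. Correction terms: proof of Theorem C

**The complex $X$.** Take $M=4$ and $D=2$. Write $B=[0,\Lambda]^2\times\Omega$, where $\Omega=[0,\Lambda]^2$ has coordinates $x_3,x_4$. Let $B_\partial=[0,\Lambda]^2\times\partial\Omega$, a solid torus in $\partial B$.

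Say that a subcomplex $X'\subset B$ *spans over* a field $\mathbb F$ if the projection induces a nonzero map
$$H_2(X',X'\cap B_\partial;\mathbb F)\to H_2(\Omega,\partial\Omega;\mathbb F).$$
Equivalently, the generator of $H_1(B_\partial;\mathbb F)$ dies in $X'\cup B_\partial$. This condition depends only on the squares of $X'$.

Let $Z$ be the union of $B_\partial$ with the cone, from the centre of $B$, on a simple closed polygon winding $p$ times in $B_\partial$. Then $H_1(Z;\mathbb F)=\mathbb F/p\mathbb F$, generated by $H_1(B_\partial;\mathbb F)$. After a large integral dilation, the union $Z'$ of the cubes of $B$ meeting $Z$ retracts onto $Z$. Thus $X=B^{(1)}\cup Z'^{(2)}$ spans over $\mathbb F$ exactly when $\operatorname{char}\mathbb F\ne p$. The complex $X_0=B^{(1)}$ spans over no field.

**The knot.** Apply Proposition 4 with signs $(+,+,-,-)$. Put $\sigma_0=1$ and $E=5e$. Make the following choices, in this order.

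1. For $1\le i\le4$, realize $f_i$ by $K_i$ with $R=\ell_i\Lambda$.
2. For $j=3,4$, choose an integer $R_j>\max(\delta_j,\ell_j\Lambda)$.
3. Realize $f_0$ by $K_0$ with $R=(\ell_1+\ell_2)\Lambda+R_3+R_4+1$.

Let $J=K_0\#K_1\#K_2\#\overline{K_3}\#\overline{K_4}$.

**A model for $V_0$.** By (F1) and Lemma 2, the complex of $\overline{K_j}$ is homotopy equivalent to the dual of $\mathcal M([-R_j,R_j])$. Up to a shift of degree, this dual is the filtered cellular complex of $(I_j,\partial I_j)$, where $I_j=[-R_j-\frac12,R_j+\frac12]$ has its vertices at the half-integers. Each cell outside $\partial I_j$ carries the negatives of the two filtration levels of its dual cell.

So the complex of $J$ is modelled by $(\Pi,\partial\Pi)$, where $\Pi=\mathbb R^3\times I_3\times I_4$. The two levels of a cell not in $\partial\Pi$ are within $5$ of the values of $\sum\sigma_i\alpha_{K_i}(t_i)$ and $\sum\sigma_i\beta_{K_i}(t_i)$ at any of its points. Twice the maximum of these two functions is
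$$w(t)=\sum_{i=0}^4\sigma_iW_{K_i}(t_i)+\Big|\sum_{i=0}^4\sigma_it_i\Big| .$$
Let $\Pi_n$ be the union of $\partial\Pi$ and the cells with both levels at most $n$. Then $V_0(J;\mathbb F)$ is the least $n$ for which
$$H_2(\Pi_n,\partial\Pi;\mathbb F)\to H_2(\Pi,\partial\Pi;\mathbb F)=\mathbb F \tag{13}$$
is nonzero.

Put
$$\iota(x)=\Big(-\sum\ell_ix_i,\ \sigma_1\ell_1x_1,\dots,\sigma_4\ell_4x_4\Big),\qquad \pi(t)=(\sigma_it_i/\ell_i)_{i=1}^4,\qquad E'=E+4\Lambda.$$
From (8), (9) and (12) we get a constant $w_0$ such that:

* **(a)** $w(\iota x)\le w_0-A+E'$ if $x\in\widetilde X\cap([0,\Lambda]^2\times\mathbb R^2)$ and $\iota x\in\Pi$;
* **(b)** $w(t)\ge w_0+A-E'$ if $\pi t\in X^*\cap(\mathbb R^2\times\Omega)$;
* **(c)** $w(t)\ge w_0-A-E'$ if $\pi t\in X_0^*\cap(\mathbb R^2\times\Omega)$.

For (a) we use the upper bounds for $K_0,K_1,K_2$, within their chosen ranges, and the global lower bounds for $K_3,K_4$. The absolute-value terms in (8) and (9) add up to $2|x_1|+2|x_2|\le4\Lambda$. For (b) and (c) the roles of the two groups of knots are exchanged, and those terms add up to $-2|x_3|-2|x_4|\ge-4\Lambda$.

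**Upper bound.** Suppose $\operatorname{char}\mathbb F\ne p$. Let $\zeta$ be a cellular relative cycle of $(X,X\cap B_\partial)$ that projects to $[\Omega]$. Form $\sum_\tau\det(\tau)\,\tau_*\zeta$, where $\tau$ runs over the group generated by the reflections in the hyperplanes $x_3\in\Lambda\mathbb Z$ and $x_4\in\Lambda\mathbb Z$.

Every edge of $\partial\zeta$ is fixed pointwise by one of these reflections, so the boundaries cancel. The sum is thus a locally finite cycle in $\widetilde X\cap([0,\Lambda]^2\times\mathbb R^2)$. It projects to the fundamental class of $\mathbb R^2$.

Apply $\iota$ and keep the part lying in $\Pi$. This is a relative cycle generating $H_2(\Pi,\partial\Pi;\mathbb F)$. By (a), it lies in $\Pi_n$ as soon as $2n\ge w_0-A+E'+10$. Hence
$$2V_0(J;\mathbb F)\le w_0-A+E'+12 .$$

**Lower bounds.** Suppose that (13) is nonzero and that $2n+10<w_0+A-E'$. Let $\Pi'$ and $\Pi''$ be the parts of $\Pi_n$ that $\pi$ maps into $\mathbb R^2\times\Omega$ and $\mathbb R^2\times\partial\Omega$, respectively. By excision, the map $H_2(\Pi',\Pi'';\mathbb F)\to H_2(\Omega,\partial\Omega;\mathbb F)$ is nonzero.

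The set $\Pi'$ is disjoint from $\partial\Pi$, so $w\le2n+10$ on it. By (b), $\pi(\Pi')$ misses $X^*$. The deformation (R) preserves $\mathbb R^2\times\Omega$ and $\mathbb R^2\times\partial\Omega$, and $\rho$ does not change $x_3,x_4$ on these sets. The nonzero map therefore factors through $H_2(X,X\cap B_\partial;\mathbb F)$. So $X$ spans over $\mathbb F$, which is impossible in characteristic $p$.

The same argument, with $X_0$ and (c), shows that $2V_0(J;\mathbb F)+10\ge w_0-A-E'$ over every field.

**Conclusion.** Put $Y=S^3_1(J)$ and $C_0=E'+12$. By (F4),
$$|d_{p'}(Y)+w_0-A|\le C_0\quad(p'\ne p),\qquad d_p(Y)+w_0-A\le-2A+C_0 . \tag{14}$$
The constant $C_0$ depends only on $X$, while $A$ can be arbitrarily large. This proves the first assertion.

Finally, suppose $\sum\lambda_{p'}d_{p'}=0$ is a finite linear relation. The Poincaré sphere has the same nonzero correction term over every field, so $\sum\lambda_{p'}=0$. Hence
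$$\sum\lambda_{p'}\,(d_{p'}(Y)+w_0-A)=0$$
for the manifolds just constructed. Letting $A\to\infty$ in (14) gives $\lambda_p=0$. This holds for every prime $p$, and then $\lambda_0=0$ as well. ∎
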